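\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\Fr}{Fr}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Fake quadrics of higher dimension and the uniqueness of the complex quadric}
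\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a compact K\"ahler manifold homeomorphic to the smooth quadric of dimension $n\geq 3$ is biholomorphic to it. For even $n$ this answers a question of Brieskorn from 1964, the analogue in higher dimension of Hirzebruch's question on simply connected fake quadrics. The main step is a uniformization theorem which recognizes quotients of the Lie ball by the equality case of an inequality for the third Chern class. It is proved by reduction to large characteristic.
\end{abstract}

\section{Introduction}
Let $Q_n\subset\PP^{n+1}$ be the smooth complex quadric. A \textbf{fake quadric}, in the classical sense, is a minimal surface of general type with the Betti numbers of $Q_2$. Hirzebruch \cite[pp.~779--780]{Hi} asked about the universal covering of such a surface, and in particular whether the surface can be homeomorphic to $Q_2$. These questions are the starting point of D\v zambi\'c's paper \cite{Dz}, which begins the classification of the fake quadrics uniformized by irreducible lattices acting on the bidisc; see also \cite{LSV}. Recently Szab\'o \cite{Sz1} found a fake quadric which is not covered by the bidisc, and Borisov--Rito \cite{BR} and Szab\'o \cite{Sz2} found examples with finite, non-trivial fundamental group.

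The same problem arises in every even dimension. Hirzebruch and Kodaira \cite{HK} showed that a K\"ahler manifold diffeomorphic to $\PP^n$ is $\PP^n$, unless $n$ is even and $c_1=-(n+1)H$, where $H$ is the positive generator of $H^2$. Yau \cite{Yau} removed the exception by proving that such a manifold is covered by the ball. Brieskorn \cite{Br} showed that a K\"ahler manifold diffeomorphic to $Q_n$, $n\geq3$, is $Q_n$, unless $n$ is even and $c_1=-nH$. He asked whether this exception occurs; the question is still recorded as open in \cite{GP}. Yau's argument does not apply, because the Miyaoka--Yau inequality is strict for such a manifold.

The purpose of this paper is to answer Brieskorn's question. Our main result is Theorem \ref{main}:
\begin{quote}
\emph{A compact K\"ahler manifold homeomorphic to $Q_n$, $n\geq3$, is biholomorphic to $Q_n$.}
\end{quote}
Thus no quadric of dimension $n\neq2$ is homeomorphic to a projective manifold of general type. The case $n=2$ is not decided here, since our method depends on the third Chern class.

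As for $\PP^n$, the result follows from a statement about the universal covering. Let $X$ be a projective manifold of dimension $n\geq3$ with $b_2=1$, $K_X\equiv nH$ and $p_1H^{n-2}=(n-2)H^n$, on which no effective divisor is numerically equivalent to $2H$. We prove in Theorem \ref{unif} that
$$0\leq c_3\big(\Omega_X(-H)\big)H^{n-3}\leq\Big(\frac43+\frac2{3n}\Big)H^n,$$
and that equality holds on the left if and only if $X$ is covered by the \textbf{Lie ball}, the bounded symmetric domain dual to $Q_n$. The class $c_3$ is not a topological invariant. But for a manifold homeomorphic to $Q_n$ the two bounds are close enough to force equality on the left.

Both bounds come from an inequality for a Higgs bundle $E$ on a threefold. We obtain it in three steps.
\begin{itemize}
\item Reduce modulo a large prime $p$ and replace $E$ by its inverse Cartier transform $\cE$, a bundle with flat connection. Bound $\ch_3(E)$ in terms of the Harder--Narasimhan filtration of $\cE$ on a surface section, taken for a Bridgeland stability condition.
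\item Show that the connection lifts to a step of this filtration, up to a small modification, wherever the slopes of the factors are sparse. Stability of $E$ forbids such a lift. So the slopes are densely distributed, and this gives the inequality.
\item If equality holds, find a second stability condition for which the connection does lift. This produces an extension of Higgs bundles, and in our application a holomorphic conformal structure on $X$.
\end{itemize}

The inequality has the form conjectured by Bayer, Macr\`i and Toda \cite{BMT} for tilt-stable objects. That conjecture fails in general \cite{Sch}; versions valid on arbitrary threefolds are given in \cite{CF,Re}. The idea of combining Riemann--Roch with pull-back under an endomorphism appears in \cite{BMS}, and with Frobenius in \cite{Sun} and in the recent work of Li, Liu, Perry and Zhao \cite{LLPZ}. We use no inequality for $\ch_3$ from these papers. Langer \cite{La} applied the inverse Cartier transform to Bogomolov's inequality for Higgs sheaves. Our estimates of cohomology are modelled on the Chern degree functions of Lahoz and Rojas \cite{LR}, and our treatment of curves on a very general surface on the method of Clemens and Voisin \cite{Cl,Vo}.

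\section{Preliminaries}
In this section and the next, $S$ is a smooth complex projective surface with $q(S)=0$ and $\Num(S)=\ZZ H$, where $H$ and $K_S$ are ample. We write $G(s)=G\otimes\OO(sH)$ and fix an integer $\tau>0$ such that $T_S(\tau)$ is globally generated.

Let $D\subset S$ be an integral curve with normalization $\pi:\tilde D\to S$, and let $\cN_D$ be the image of $T_S\to\OO_D(D)$. The \textbf{normal bundle} of $D$ is the line bundle $N_D=\cN_D\cdot\OO_{\tilde D}$. It equals $\pi^*T_S/T_{\tilde D}$ modulo torsion. It also equals $\pi^*\OO(D)(-Z)$, where $Z$ is cut out by the partial derivatives of a local equation of $D$.

\subsection{Reduction modulo $p$}
We define $S$, and any finite amount of further data, over an integral domain $R$ which is smooth of finite type over $\ZZ$. For every large prime $p$ we choose a homomorphism $R\to\overline{\mathbb F}_p$ and a lift of it to the Witt vectors $W_2(\overline{\mathbb F}_p)$. Reductions are denoted by the same letters, and $O(\cdot)$, $o(\cdot)$ refer to $p\to\infty$.

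We enlarge $R$ freely. In this way a constructible property which holds for all complex members of a bounded family holds for all members in characteristic $p$. In particular we may assume that $H^0(S,\Omega_S)=0$ for every reduction, and that every numerically trivial line bundle on a reduction comes from one of the finitely many in characteristic zero. The Picard number of a reduction may be larger than one.

For a bounded complex $G$ of coherent sheaves and $t\in\RR$ put
$$r=\ch_0(G),\quad c=\frac{\ch_1(G)H}{H^2},\quad e=\frac{\ch_2(G)}{H^2}-C_0r,\qquad c_t=c-tr,\quad e_t=e-tc+\frac{t^2}2r,$$
and $\mu=c/r$. Here $C_0\geq0$ is an integer such that every slope semistable torsion-free sheaf on every reduction satisfies
\begin{equation}\label{bog}
c^2\geq 2re,\qquad\text{equivalently}\qquad c_t^2\geq2re_t.
\end{equation}
It exists by the Hodge index theorem and a theorem of Koseki \cite{Ko}: on a minimal surface of general type in positive characteristic, such sheaves satisfy $\ch_1^2-2\ch_0\ch_2\geq-C\ch_0^2$, with $C$ depending only on $K^2$ and $\chi(\OO)$.

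A \textbf{Higgs sheaf} is a coherent sheaf $E$ with a linear map $\theta:E\to E\otimes\Omega$ such that $\theta\wedge\theta=0$. We write $\Fr$ for the absolute Frobenius.

\begin{thm}[Ogus--Vologodsky \cite{OV}, see also \cite{LSZ}]\label{OV}
On a smooth variety over $\overline{\mathbb F}_p$ with a lift to $W_2$ there is an exact equivalence $C^{-1}$ from Higgs sheaves which are nilpotent of order $<p$ to coherent sheaves with a flat connection whose $p$-curvature is nilpotent of order $<p$. It sends $(E,0)$ to $\Fr^*E$ with its canonical connection, and it commutes with pull-back along morphisms which lift to $W_2$.
\end{thm}

Filtering by the images of the powers of $\theta$, we see that $\ch_i(C^{-1}E)=p^i\ch_i(E)$.

\begin{lemma}\label{slopes}
Let $D$ be a fixed effective divisor on $S$, possibly zero. Let $G$ be a torsion-free sheaf of bounded rank on a reduction, with a connection $G\to G\otimes\Omega_S(D)$. Suppose that $c_\beta(G)\geq0$, and that $c_\beta\leq0$ for all invariant subsheaves of smaller rank. Then $\mu_{\max}(G)-\mu_{\min}(G)=O(1)$.
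\end{lemma}
\begin{proof}
A proper non-zero step $G'$ of the slope filtration has $c_\beta>0$, so it is not invariant. The connection induces a non-zero linear map $G'\otimes T_S(-D)\to G/G'$. Hence consecutive slopes differ by at most $\tau+c(\OO(D))$.
\end{proof}

\subsection{Stability conditions and semicircles}
We work on a reduction of $S$. Let $\cA_\beta\subset D^b(S)$ be the abelian category of complexes $G$ with cohomology in degrees $-1$ and $0$ such that $\mu_{\max}(\cH^{-1}G)\leq\beta<\mu_{\min}(\cH^0G)$. Torsion sheaves have $\mu=\infty$. We have $c_\beta\geq0$ on $\cA_\beta$. For $\alpha>0$ we define the \textbf{slope}
$$\nu=\beta+\frac{e_\beta-\alpha^2r/2}{c_\beta},$$
with $\nu=\infty$ if $c_\beta=0$. For torsion sheaves $\nu=e/c$. The following facts are standard consequences of (\ref{bog}); see \cite[Sections 3, 4 and Appendix B]{BMS}, \cite[Section 6]{MS}, and \cite{Ko} for positive characteristic.
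\begin{itemize}
\item The slope defines a Bridgeland stability condition $\sigma_{\alpha,\beta}$, which varies continuously with the point $(\beta,\alpha)$ of the upper half plane. In particular Harder--Narasimhan (HN) filtrations exist, the smallest phase of an object is continuous, and walls are locally finite.
\item Semistable objects satisfy (\ref{bog}). Objects of $\cA_\beta$ with $c_\beta=0$ have $e_\beta\geq0$.
\item A semistable object $G$ of finite slope $\nu$ lies in the heart and is semistable at every point of the semicircle with centre $\nu$ through $(\beta,\alpha)$.
\end{itemize}
The end points of this semicircle are
\begin{equation}\label{uv}
u(\nu)=\nu-\sqrt{(\nu-\beta)^2+\alpha^2},\qquad v(\nu)=\nu+\sqrt{(\nu-\beta)^2+\alpha^2}.
\end{equation}
Both increase with $\nu$. We say that $G$ is \textbf{semistable on} $(u,v)$. Then $G\in\cA_t$ for $u<t<v$, so $\mu_{\min}(\cH^0G)\geq v$ and $\mu_{\max}(\cH^{-1}G)\leq u$. The definition of $\nu$ says that $e-\frac{u+v}2c+\frac{uv}2r=0$. Hence there are real numbers $a,b$ with
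\begin{equation}\label{ab}
2e_t(G)=a(v-t)^2-b(t-u)^2,\qquad c_t(G)=a(v-t)+b(t-u),\qquad r(G)=a-b
\end{equation}
for all $t$. Since $ab(v-u)^2=c^2-2re\geq0$ and $c_\beta>0$, we have $a,b\geq0$.

Note that a subobject in $\cA_\beta$ of a torsion-free sheaf is a torsion-free sheaf, although it need not be a subsheaf. So all HN factors of a torsion-free sheaf in $\cA_\beta$ have finite slope.

\begin{lemma}\label{hom}
\begin{enumerate}
\item[a)] If $G_i$ is semistable on $(u_i,v_i)$ with $u_1>u_2$ and $v_1>v_2$, then $\Hom(G_1,G_2)=0$.
\item[b)] There is a constant $C_1$ with the following property. Let $G$ be semistable on $(u,v)$ and let $L\equiv sH$ be a line bundle, $s\in\ZZ$. Then $\Hom(L,G)=0$ if $s>v+C_1$, and $\Hom(G,L[1])=0$ if $s<u-C_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
a) If $u_1<v_2$, the semicircles meet, and at the common point $G_1$ has the larger slope. Otherwise choose $u_2<u<v_2\leq u_1<v<v_1$. The semicircle $\Gamma$ with ends $u,v$ meets both. Let $\phi_\Gamma$ be the phase which corresponds, at a point of $\Gamma$, to the slope $(u+v)/2$. The smallest phase of $G_1$ exceeds $\phi_\Gamma$ at the intersection with the first semicircle. If $\Hom(G_1,G_2)\neq0$, it is less than $\phi_\Gamma$ at the intersection with the second. So it equals $\phi_\Gamma$ somewhere on $\Gamma$. Then $G_1$ has a non-zero map to an object semistable on $(u,v)$, contrary to the first case.

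b) For $\beta=s-1/H^2$ the object $L$ has the least positive value of $c_\beta$, and it has no non-zero subobject with $c_\beta=0$. Hence it is $\sigma_{1,\beta}$-semistable. The same holds for $L[1]$ and $\beta=s+1/H^2$. The two semicircles have their ends at bounded distance from $s$, and we apply a).
\end{proof}

\begin{lemma}\label{triangle}
Let $G$ be semistable on $(u,v)$ with slope $\nu$, let $u<t<v$, and let $0\to A\to G\to B\to0$ be exact in $\cA_t$. Then
\begin{enumerate}
\item[a)] $2e_t(A)\leq(v-t)c_t(A)$ and $-2e_t(B)\leq(t-u)c_t(B)$;
\item[b)] $2e_t(A)\leq a(v-t)^2$ and $-2e_t(B)\leq b(t-u)^2$;
\item[c)] if $G$ is a torsion sheaf with $c=c(G)\leq(v-u)/2$, then
$$e_t(A)\leq c\,(\nu-t)_++c^2/2,\qquad -e_t(B)\leq c\,(t-\nu)_++c^2/2.$$
\end{enumerate}
\end{lemma}
\begin{proof}
Take HN filtrations at the point of the semicircle above $t$. The factors of $A$ have right end point at most $v$. The factors of $B$ have left end point at least $u$, or else $c_t=0\leq e_t$. So a) follows from (\ref{ab}). Eliminating $c_t(A)$ and $c_t(B)$, whose sum is $c_t(G)$, gives b).

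In c), move vertically above $t$ to the concentric semicircle of radius $|t-\nu|+c$. On the way we meet only radii $\varrho\geq c$, and for radius $\varrho$ we have $a=b=c/2\varrho<1$. If semistability were lost, then at some point $G$ would be an extension of semistable objects of the same slope, with a subobject $G'$ of non-zero rank. As $G'$ is a sheaf, this gives $a\geq a(G')\geq r(G')\geq1$, a contradiction. Now apply b) on the new semicircle, where $a(v-t)\leq c$ and $b(t-u)\leq c$.
\end{proof}

From now on $\alpha=\lfloor p^{2/3}\rfloor$.

\begin{lemma}\label{h0}
Let $s\in\ZZ$ and $t=s-2\alpha$. Let $F\in\cA_t$ be a torsion-free sheaf with $c_t(F)=O(p)$, and let $F^+$ be the step of its $\sigma_{\alpha,t}$-HN filtration with slopes $\geq t$. Then
$$h^0(F(-s))/H^2\leq e_t(F^+)+O(\alpha p).$$
\end{lemma}
\begin{proof}
The factors of $F/F^+$ have $v<t+\alpha$. By Lemma \ref{hom}, $h^0(F(-s))\leq h^0(F^+(-s))$. This is at most $h^0(F^+(-s'))$ with $s'=t-2\alpha$, since $F^+$ is torsion-free and $4\alpha H$ is effective. The factors of $F^+$ have $u\geq t-\alpha$ and $v\geq t+\alpha$. By Serre duality, Lemma \ref{hom} and $\mu_{\min}(F^+)\geq t+\alpha$, the sheaf $F^+(-s')$ has no higher cohomology. As $\alpha r(F^+)\leq c_t(F^+)=O(p)$, Riemann--Roch gives the claim.
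\end{proof}

\subsection{Growth of lattices under a connection}
The next lemma says that the poles created by differentiation along a curve grow fastest in the normal direction. Let $\kappa$ be a field with a derivation $\partial_y$, extended coefficientwise to $\kappa((x))$. Consider a vector space of dimension at most $r$ over $\kappa((x))$ with commuting operators $\nabla_x,\nabla_y$ which satisfy the Leibniz rule for $d/dx$ and $\partial_y$. For a $\kappa[[x]]$-lattice $F_0$ put $F_k=F_{k-1}+\nabla_xF_{k-1}+\nabla_yF_{k-1}$.

\begin{lemma}\label{gabber}
Given $r,m\geq1$ there is an $N$ such that, if $\operatorname{char}\kappa>N$ and $F_1\subset x^{-m}F_0$, then $\nabla_y^NF_0\subset F_{N-1}$.
\end{lemma}
\begin{proof}
First let $\operatorname{char}\kappa=0$ and allow $N$ to depend on the data. The module $\Gamma=F_0\oplus\bigoplus_{k\geq1}F_k/F_{k-1}$ is finitely generated over $\kappa[[x]][\xi,\zeta]$, where $\xi,\zeta$ are the symbols of $\nabla_x,\nabla_y$. By Gabber's theorem \cite{Ga}, every minimal prime $\mathfrak q$ of its support is closed under the Poisson bracket. We claim that $\zeta\in\mathfrak q$. If $x\notin\mathfrak q$, this holds because $x^m\zeta\Gamma=0$. Let $x\in\mathfrak q$. The length of $F_k/F_{k-1}$ is at most $rm$, so $\mathfrak q\neq(x)$. Thus $\mathfrak q$ contains a non-zero form in $\kappa[\xi,\zeta]$. The bracket with $x$ is $\pm\partial/\partial\xi$, and repeated brackets give a power of $\zeta$. This proves the claim, and so $\zeta^N\Gamma=0$ for some $N$.

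Now suppose the lemma is false. The inclusion for $N$ implies the one for $N+1$. So there are data over fields $\kappa_i$ of characteristic $>i$, all of the same dimension, for which it fails for all $N\leq i$. In a basis $(w_j)$ of $F_0$ the operators are given by two matrices over $x^{-m}\kappa_i[[x]]$. Their coefficients define data of the same kind over a non-principal ultraproduct of the $\kappa_i$, which has characteristic zero. There the inclusion holds for some $N$. For fixed $N$ it says that all $\nabla_y^Nw_j$ lie in $F_{N-1}$. This is the solvability of a finite linear system in $x^{-mN}F_0/F_0$, whose coefficients are universal polynomials in finitely many coefficients of the matrices and their derivatives. By \L o\'s's theorem it holds for infinitely many $i$, a contradiction.
\end{proof}

\section{The third Chern character of a Higgs bundle}\label{higgs}
Suppose now that $S\in|mH|$ on a smooth complex projective threefold $Y$ with ample divisor $H$. Let $E$ be a nilpotent Higgs bundle on $Y$ and $\beta_0\in\QQ$. Let $\eps_i$ be the product of $H^{3-i}$ with the degree $i$ part of $e^{-\beta_0H}\ch(E)$, divided by $H^3$. Throughout the section we assume:
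\begin{enumerate}
\item[(H1)] $\deg N_D\geq-\frac23D^2$ for every integral curve $D\subset S$;
\item[(H2)] $\eps_1=1$ and $\eps_2\leq-\frac12$;
\item[(H3)] every Higgs subsheaf of $E|_S$ of smaller rank has $c_{\beta_0}\leq0$.
\end{enumerate}
Curves of bounded degree form a bounded family. So we may assume that on each reduction every integral curve $D$ with $c(\OO_D)\leq2\tau$ is numerically an integral multiple of $H$ and satisfies (H1). Saturated subsheaves of $E|_S$ with $c_{\beta_0}>0$ are bounded by Grothendieck's lemma \cite[1.7.9]{HL}, so we may also assume (H3) on each reduction.

Put $\cE_Y=C^{-1}E$ and $\cE=\cE_Y|_S=C^{-1}(E|_S)$. By Theorem \ref{OV}, every quotient $Z$ of $\cE$ by an invariant subsheaf satisfies
\begin{equation}\label{quot}
c_{\beta_0p}(Z)\geq p,\qquad\text{or $Z$ has finite length divisible by $p^2$.}
\end{equation}
By Lemma \ref{slopes}, $\mu_{\min}(\cE)\geq\beta_0p+p/r(E)-O(1)$.

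\subsection{Lifting the connection}
Let $\beta\leq\beta_0p$ with $\beta=O(p)$, so that $\cE\in\cA_\beta$. Let $G_i$ be the HN factors of $\cE$ for $\sigma_{\alpha,\beta}$. We write $\nu_i,u_i,v_i,a_i,b_i$ for their invariants, and $d_i=c_\beta(G_i)$. Thus $\sum d_i=c_\beta(\cE)=O(p)$. A factor is called \textbf{small} if it is a torsion sheaf and $d_i\leq\alpha$. For $\nu\in\RR$ let
$$0\to A_\nu\to\cE\to B_\nu\to0$$
be the sequence in $\cA_\beta$ in which $A_\nu$ collects the factors with $\nu_i\geq\nu$. Let $M_\nu=\cH^{-1}(B_\nu)$ be the kernel of the sheaf map $A_\nu\to\cE$.

\begin{lemma}\label{ranks}
\begin{enumerate}
\item[a)] $A_\nu$ is locally free of rank $O(p/\alpha)$, with $\mu_{\min}(A_\nu)\geq v(\nu)$ and $\mu_{\max}(M_\nu)\leq u(\nu)$.
\item[b)] Fix $\eta>0$. In the range $|\nu-\beta|\geq\eta p$ the rank of $A_\nu$ is $O(1)$, and all but $O(1)$ factors are torsion sheaves.
\end{enumerate}
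\end{lemma}
\begin{proof}
a) We have $A_\nu\in\cA_t$ for $\beta\leq t<v(\nu)$ and $B_\nu\in\cA_t$ for $u(\nu)<t\leq\beta$. This gives the bounds for $\mu$. They imply $\alpha r(A_\nu)\leq c_\beta(\cE)$ if $\nu\geq\beta$, and $\alpha r(M_\nu)\leq c_\beta(\cE)$ otherwise. The double dual of $A_\nu$ is an extension of a sheaf of finite length by $A_\nu$, so it has no non-zero map to $B_\nu$. Its map to $\cE$ therefore factors through $A_\nu$, which forces $A_\nu=A_\nu^{**}$.

b) If $\nu_i\geq\beta+\eta p$, then $d_i\geq2\eta p\,r(\cH^0G_i)$. So $\sum r(\cH^0G_i)=O(1)$, summed over these factors. The same holds for $\sum r(\cH^{-1}G_i)$, because $r(A_{\beta+\eta p})\geq0$. If $\nu_i\leq\beta-\eta p$, then $d_i\geq2\eta p\,r(\cH^{-1}G_i)$, and we argue in the same way using $r(B_\nu)\leq r(E)$.
\end{proof}

A factor which is a torsion sheaf is pure of dimension one and semistable for the slope $e/c$. In a range of slopes containing only such factors, the $A_\nu$ are nested subsheaves with a common generic fibre.

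\begin{lemma}\label{conn}
Fix $\eta>0$. Let $\nu_*=O(p)$ be such that all factors with $|\nu_i-\nu_*|\leq2\eta p$ are torsion sheaves. For large $p$ the generic fibre of $A_{\nu_*}$ has a flat connection, compatible with that of $\cE$, such that $\nabla A_\nu\subset A_{\nu-\tau}\otimes\Omega_S$ whenever $|\nu-\nu_*|\leq\eta p$.
\end{lemma}
\begin{proof}
We first show that $\Hom(G_i\otimes T_S,G_j)=0$ if $\nu_i\geq\nu$ and $\nu_j<\nu-\tau$. Choose an exact sequence $0\to P\to\OO(-\tau)^k\to T_S\to0$. If both factors are torsion sheaves, the claim follows from $\Hom(G_i(-\tau),G_j)=0$. Otherwise $[\nu_j,\nu_i]$ contains an interval of length $\eta p$ at distance $O(p)$ from $\beta$. By (\ref{uv}), $u_i-u_j$ and $v_i-v_j$ are then at least a fixed multiple of $\alpha^2/p$, which tends to infinity. So $\Hom(G_i(-\tau),G_j)=0$ by Lemma \ref{hom}. Moreover
$$\Hom(G_i\otimes P[1],G_j)=\Hom(\cH^0G_i\otimes P,\cH^{-1}G_j)=0,$$
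because $v_i-u_j\geq2\alpha$ and $P$ is fixed. This proves the claim. Hence $\Hom(A_\nu,B_{\nu-\tau}\otimes\Omega_S)=0$.

Let $J$ be the exact functor of first jets, with its triangles $G\otimes\Omega_S\to JG\to G$. The connection of $\cE$ is a splitting $\cE\to J\cE$. The composite $A_\nu\to\cE\to J\cE\to JB_{\nu-\tau}$ becomes zero in $B_{\nu-\tau}$, so it is zero by the vanishing just proved. We obtain a lift $A_\nu\to JA_{\nu-\tau}$. Its projection to $A_{\nu-\tau}$ is the inclusion, since $A_{\nu-\tau}\to\cE$ is a monomorphism in $\cA_\beta$. Such a lift is the same as a connection $A_\nu\to A_{\nu-\tau}\otimes\Omega_S$ compatible with that of $\cE$.

The difference of two such connections, and the curvature of one, are linear maps $A_\nu\to M_{\nu'}\otimes\Omega_S^k$ with $\nu'\leq\nu$ and $k=1,2$. They vanish, because $v(\nu)-u(\nu')\geq2\alpha$.
\end{proof}

The following dichotomy is the main step of the proof.

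\begin{prop}\label{density}
Fix a compact interval $I$ and $\eps>0$. For every large $p$ one of the following holds.
\begin{enumerate}
\item[a)] There are $\nu'\leq\nu$ in $\beta+pI$ and inclusions $A_\nu\subset F\subset A_{\nu'}$ of vector bundles of equal rank, such that $F$ has a flat connection for which $F\to\cE$ is horizontal. Moreover $c(F/A_\nu)=O(1)$ and $e(F/A_\nu)=O(p)$.
\item[b)] The sum of the $d_i$ over the small factors with $\nu_i\in\beta+pI$ is at least $(\frac43|I|-\eps)p$.
\end{enumerate}
\end{prop}
\begin{proof}
Remove from $\beta+pI$ neighbourhoods of its end points and of $\beta$, and then neighbourhoods of the slopes of the factors in the remaining range which are not torsion sheaves. By Lemma \ref{ranks} we can take their radii to be fixed multiples of $p$ and their total length to be less than $\eps p/2$. What remains is a union of $O(1)$ intervals, on which Lemma \ref{conn} applies and the rank of $A_\nu$ is bounded. We prove the following statement for each point $\nu_*$ of this union:
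\begin{equation}\label{window}
\text{either a) holds, or there is $\delta\geq1$, $\delta=O(1)$, with}\sum_{\nu_*-\delta\leq\nu_i<\nu_*}d_i\geq\tfrac43\delta.
\end{equation}
This suffices. If a) fails, we cover the intervals by consecutive windows as in (\ref{window}). Only $O(p/\alpha)$ windows contain a factor which is not small, and b) follows.

Put $\nu=\nu_*-\tau$ and $G=A_\nu/A_{\nu_*}$. If $c(G)\geq\frac43\tau$, take $\delta=\tau$. So assume $c(G)<\frac43\tau$. Let $F_{-1}=A_{\nu_*}$, $F_0=A_\nu$ and $F_k=F_{k-1}+\nabla_{T_S}F_{k-1}$ for $k\geq1$. Then
$$\Gamma=\bigoplus_{k\geq0}\Gamma_k,\qquad\Gamma_k=F_k/F_{k-1},$$
is a graded $\Sym T_S$-module generated by $\Gamma_0=G$. Put $w_k=c(F_k/F_0)$. We claim that there is a constant $C_2>0$, independent of $k$ and $p$, such that
\begin{equation}\label{van}
H^1(\Gamma_k(s))=0\qquad\text{for }s\geq-\nu+\tfrac23w_k+C_2.
\end{equation}

The Fitting support $\Delta$ of $G$ is a divisor of bounded degree, and all slopes of $G$ are at least $\nu$. Hence $H^1(G(s))=\Hom(G(s),\omega_\Delta)^*$ vanishes once $s+\nu$ exceeds a constant. By Castelnuovo--Mumford regularity, $G(C_3-\lfloor\nu\rfloor)$ is globally generated for a constant $C_3$.

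For a component $D\equiv dH$ of $\Delta$, let $\mathfrak p_D\subset\Sym T_S$ be the ideal generated by $\OO(-D)$ and by the kernel of $T_S\to\cN_D$. Thus $\Sym T_S/\mathfrak p_D=\Sym_{\OO_D}\cN_D$. The two generating sheaves lie in bounded families, so we may assume that their twists by $C_3H$ are globally generated. In \'etale coordinates $x,y$ with $D=\{x=0\}$, the ideal $\mathfrak p_D$ is generated by $x$ and $\partial_y$. At the generic point of $D$ a bounded power of $x$ kills $G$, and hence $\Gamma$. By Lemma \ref{gabber}, a bounded power $\mathfrak p_D^N$ kills $\Gamma$ there.

Filter $\Gamma$ by multiplying successively by the ideals $\mathfrak p_D$, each $N$ times. The number of steps is bounded, and the last term has finite support in each degree. Each successive quotient is a module over some $\Sym\cN_D$. Its part of degree $k$ is a quotient of a direct sum of sheaves
$$\Sym^j\cN_D(\lfloor\nu\rfloor-iC_3),\qquad 0\leq j\leq k,\quad i=O(1).$$
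If $D$ is not in the support of $\Gamma_k$, this part has finite support. Otherwise $D$ is in the support of $\Gamma_1,\dots,\Gamma_k$, and so $kd\leq w_k$. Modulo torsion, $\Sym^j\cN_D$ contains with finite colength the sheaf $\pi_*(N_D^j\otimes\mathfrak c)$, where $\mathfrak c=\omega_{\tilde D}\otimes\pi^*\omega_D^{-1}$ is the conductor. Therefore $H^1(\Sym^j\cN_D(s))=0$ as soon as $j\deg N_D+sHD>\deg\omega_D$. By (H1) this holds once $s-\frac23jd$ exceeds a constant. Since $H^1$ is right exact on sheaves of dimension at most one, (\ref{van}) follows.

The vanishing (\ref{van}) also holds for $F_k/F_0$ and for each of its quotients $Z$. Put $\delta_k=\frac23w_k+C_2+1$. Since $K_S$ is ample, Riemann--Roch gives
\begin{equation}\label{low}
e(Z)\geq(\nu-\delta_k)\,c(Z).
\end{equation}
Fix an integer $k_0\geq12(C_2+1+\tau)$ and let $k\leq k_0$. Then $w_k=O(1)$, because $\Gamma_k$ is a quotient of $G\otimes\Sym^kT_S$. By Lemma \ref{conn}, $F_k\subset A_{\nu-k\tau}$. The image of $F_k/F_0$ in $A_{\nu-k\tau-\delta_k}/A_{\nu-\delta_k}$ is zero by (\ref{low}), since all slopes of the target are less than $\nu-\delta_k$. Thus
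$$F_k\subset A_{\nu-\delta_k}.$$

Suppose that $\Gamma_{k+1}$ has finite support for some $0\leq k<k_0$. Then $\nabla$ preserves $F_k$ in codimension one, so it preserves $F=F_k^{**}\subset A_{\nu-\delta_k}$. We have $c(F/A_\nu)=w_k$ and $(\nu-\delta_k)w_k\leq e(F/A_\nu)\leq\nu w_k$, and a) holds. Otherwise $w_{k_0}\geq k_0$, which gives $w_{k_0}\geq\frac43(\delta_{k_0}+\tau)$. Then (\ref{window}) holds with $\delta=\delta_{k_0}+\tau$.
\end{proof}

\subsection{The inequality}
Now take $\beta=\beta_0p$. Then $\sum d_i=p$ and $\sum d_i(\nu_i-\beta)=\eps_2p^2+o(p^2)$. Let $\lambda_p$ be the probability measure with mass $d_i/p$ at $(\nu_i-\beta)/p$, and let $\lambda'_p$ be its part coming from the small factors. Passing to a subsequence of primes, we may assume that these measures converge vaguely to $\lambda$ and $\lambda'$. We may also assume that the least and the greatest point of the support of $\lambda_p$ converge to $x_0,x_1\in[-\infty,\infty]$. Clearly $x_0\leq\eps_2\leq x_1$.

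\begin{lemma}\label{measure}
We have $\lambda\geq\lambda'\geq\frac43dx$ on $(x_0,x_1)$. In particular $x_1-x_0\leq\frac34$, all $\nu_i$ are $O(p)$, and $\lambda$ is a probability measure on $[x_0,x_1]$ with mean $\eps_2$.
\end{lemma}
\begin{proof}
It is enough to exclude case a) of Proposition \ref{density} for $I\subset(x_0,x_1)$ and large $p$. In that case $A_\nu\neq0$ and $B_{\nu'}\neq0$. The quotient $B=\cE/F$ in $\cA_\beta$ therefore has $c_\beta(B)=yp$ with $0<y<1$. The degree of a bundle with connection on a smooth curve is divisible by $p$. Applied to $F$ on a hyperplane section, this shows that $y$ has bounded denominator.

By (\ref{quot}), the cokernel $\cH^0B$ of $F\to\cE$ has finite length. So the kernel $M=\cH^{-1}B$ has $c_\beta(M)=-yp$, and $r(B)<0$. All slope factors of $M$ have $c_\beta\leq0$, and (\ref{bog}) gives
$$e_\beta(B)\geq-e_\beta(M)\geq-y^2p^2/2.$$
On the other hand, the slope of $B_\nu$ is at most that of $\cE$, and $r(B_\nu)<0$. Hence
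$$e_\beta(B)=e_\beta(B_\nu)+O(p)\leq\eps_2yp^2+o(p^2)\leq-yp^2/2+o(p^2).$$
This is a contradiction, since $y$ is bounded away from $0$ and $1$.
\end{proof}

Next we bound $\eps_3$ by Castelnuovo's method of restriction to a section. For $t>\beta$ let $A(t)$ be the step of the filtration formed by the factors with $v_i>t$. It is a torsion-free sheaf in $\cA_t$ with $c_t\leq p$. In the notation of Lemma \ref{h0}, define
$$\psi(t)=e_t(A(t)^+)\quad\text{for }t>\beta,\qquad\psi(t)=-e_t(\cE/\cE^+)\quad\text{for }t\leq\beta-2\alpha.$$

\begin{lemma}\label{cast}
There is a subset $\Sigma$ of an arithmetic progression of difference $m$, consisting of integers $t=O(p)$ at which $\psi$ is defined, such that
\begin{equation}\label{sum}
\eps_3p^3\leq m\sum_{t\in\Sigma}\psi(t)+O(\alpha p^2).
\end{equation}
Moreover $\psi(t)\leq\sum\phi_i(t)$, summed over the $i$ with $u_i<t<v_i$, where
\begin{equation}\label{phi1}
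\phi_i(t)=\tfrac12a_i(v_i-t)^2\quad(t>\beta),\qquad\phi_i(t)=\tfrac12b_i(t-u_i)^2\quad(t<\beta).
\end{equation}
For a small factor one may take instead
\begin{equation}\label{phi2}
\phi_i(t)=d_i(\nu_i-t)_++d_i^2/2\quad(t>\beta),\qquad\phi_i(t)=d_i(t-\nu_i)_++d_i^2/2\quad(t<\beta).
\end{equation}
\end{lemma}
\begin{proof}
Let $s_0=\lfloor\beta\rfloor$. Riemann--Roch on $Y$ gives $\chi(\cE_Y(-s_0))=\eps_3p^3H^3+O(p^2)$. We bound $\chi$ by $h^0+h^2$ and use the restriction sequences for $S$ together with Serre vanishing. This gives
$$\chi(\cE_Y(-s_0))\leq\sum_{s\geq s_0}h^0(\cE(-s))+\sum_{s<s_0}h^1(\cE(-s)),$$
where $s\equiv s_0\bmod m$. By Lemma \ref{hom} b) and Serre duality, the terms vanish outside a range $s=O(p)$. Below this range $h^1=h^2=0$, so Riemann--Roch and monotonicity give $h^0(\cE(-s))=O(p^2)$ within it. The terms with $s_0\leq s\leq\beta+2\alpha$ therefore contribute $O(\alpha p^2)$. Let $\Sigma$ consist of the numbers $t=s-2\alpha$ for the other $s$ in the range.

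If $t>\beta$, then $h^0(\cE(-s))\leq h^0(A(t)(-s))$ by Lemma \ref{hom} b). If $s<s_0$, then $h^2(\cE(-s))=0$ by the bound for $\mu_{\min}(\cE)$, so $h^1=h^0-\chi$. In both cases Lemma \ref{h0} bounds the term by $(H|_S)^2\psi(t)+O(\alpha p)$. As $(H|_S)^2=mH^3$, we get (\ref{sum}).

For $t>\beta$, the object $A(t)^+$ is filtered in $\cA_t$ by subobjects of the $G_i$ with $v_i>t$. For $t\leq\beta-2\alpha$, the HN factors of $\cE/\cE^+$ have end points $u<t-\alpha$ and $v<t+\alpha<\beta$. By Lemma \ref{hom} a) they receive no non-zero map from the $G_i$ with $u_i\geq t$. So $\cE\to\cE/\cE^+$ factors through the iterated extension of the $G_i$ with $u_i<t$, which lies in $\cA_t$. Hence $\cE/\cE^+$ is filtered by quotients of these $G_i$. In both cases we apply Lemma \ref{triangle} b) and c).
\end{proof}

\begin{thm}\label{ineq}
Under the assumptions (H1)--(H3) we have $\eps_3\leq\frac23\eps_2^2$. If equality holds, then $x_0=x_1$.
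\end{thm}
\begin{proof}
Each $\phi_i$ is monotone on either side of $\beta$ and is $O(pd_i)$. So we may replace its Riemann sum by its integral, with total error $O(p^2)$. We have $d_i=a_i(v_i-\beta)+b_i(\beta-u_i)$, and both $v_i-\beta$ and $\beta-u_i$ are at most $2|\nu_i-\beta|+\alpha$. Up to $O(\alpha pd_i)$, the integral over $(u_i,v_i)$ is therefore at most $\frac23d_i(\nu_i-\beta)^2$ for (\ref{phi1}), and $\frac12d_i(\nu_i-\beta)^2$ for (\ref{phi2}). In the limit (\ref{sum}) becomes
$$6\eps_3\leq4\int x^2d\lambda-\int x^2d\lambda'.$$
Let $\ell\leq\frac34$ be the length and $z$ the midpoint of $[x_0,x_1]$. By Lemma \ref{measure}, $\int(x-x_0)(x_1-x)\,d\lambda\geq\frac29\ell^3$. Hence
$$\int x^2d\lambda\leq\eps_2^2-(z-\eps_2)^2+\frac{\ell^2}4-\frac{2\ell^3}9,\qquad\int x^2d\lambda'\geq\frac43\ell z^2+\frac{\ell^3}9.$$
The minimum over $z$ of $4(z-\eps_2)^2+\frac43\ell z^2$ is $4\eps_2^2\ell/(3+\ell)$, which is at least $\frac4{15}\ell$. We conclude that
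$$6\eps_3\leq4\eps_2^2-\ell\Big(\ell^2-\ell+\frac4{15}\Big)\leq4\eps_2^2-\frac{\ell}{60}.$$
Both assertions follow.
\end{proof}

\subsection{The case of equality}
\begin{thm}\label{equal}
Assume (H1)--(H3) with $\beta_0=0$, $\eps_2=-\frac12$ and $\eps_3=\frac16$. Then on the complex surface $S$ there is a non-split extension of Higgs bundles
$$0\to(L,0)\to W\to E|_S\to0,$$
where $L\equiv-H$ is a line bundle.
\end{thm}
\begin{proof}
By Theorem \ref{ineq} we have $\nu_i=-p/2+o(p)$, $u_i=-p+o(p)$ and $v_i=o(p)$, uniformly in $i$. As $\sum(a_iv_i-b_iu_i)=p$, the bounds (\ref{phi1}) give $\psi(t)\leq\frac12(p+t)_+^2+o(p^2)$ for $t<0$ and $\psi(t)\leq o(p^2)$ for $t>0$. The integral of $\frac12(p+t)^2$ over $[-p,0]$ is $p^3/6$. So (\ref{sum}) forces the existence of $t\in\Sigma$ with
$$t=-p/2+o(p),\qquad\psi(t)\geq p^2/8-o(p^2).$$

For a quotient $B$ of $\cE$ in $\cA_t$ put $y(B)=c_t(B)/p$ and $z(B)=-e_t(B)/p^2$. For $\cE$ itself these tend to $1+r(E)/2$ and $-r(E)/8$. The object $B$ is filtered by quotients of the $G_i$, and the kernel of $\cE\to B$ by subobjects. Lemma \ref{triangle} a) therefore gives
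\begin{equation}\label{tri}
z(B)\leq\tfrac14y(B)+o(1),\qquad z(B)\leq\tfrac14(1-y(B))+o(1).
\end{equation}

From now on $A_\nu$, $B_\nu$, $M_\nu$ refer to $\sigma_{\alpha,t}$. As $z(B_t)=\psi(t)/p^2$, (\ref{tri}) shows that $(y,z)(B_t)\to(\frac12,\frac18)$. Let $t-0.24p\leq\nu\leq t$. The kernel of $B_t\to B_\nu$ has slopes in this interval and rank $O(p/\alpha)$, so
$$-o(1)\leq z(B_t)-z(B_\nu)\leq0.24\,\big(y(B_t)-y(B_\nu)\big)+o(1).$$
Since $0.24<\frac14$, (\ref{tri}) now gives $(y,z)(B_\nu)\to(\frac12,\frac18)$, uniformly in $\nu$. Thus case b) of Proposition \ref{density} fails for $\beta=t$, $I=[-0.24,-0.2]$ and $\eps=0.01$. We obtain a horizontal map $F\to\cE$ whose cone $B$ satisfies $(y,z)(B)\to(\frac12,\frac18)$.

By (\ref{quot}) the cokernel $Z$ of this map has finite length divisible by $p^2$. The kernel $M$ has $c_t(M)=-p/2+o(p)$. It is contained in $M_{\nu'}$, so $\mu_{\max}(M)\leq t-0.4p$. Hence $M$ has rank one, and being reflexive it is a line bundle. The $p$-curvature of its connection is the Frobenius pull-back of a global $1$-form, so it is zero. By Cartier descent $M=\Fr^*L$. We have $c(L)=-1+o(1)$ and
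$$z(B)=\frac18-\frac12\Big(c(L)^2-\frac{L^2}{H^2}\Big)-\frac{\operatorname{length}Z}{p^2H^2}+o(1).$$
The two subtracted terms are non-negative. They and $c(L)$ have bounded denominators. For large $p$ it follows that $Z=0$, $c(L)=-1$ and $L^2=H^2$. So $L\equiv-H$ by the Hodge index theorem.

Now $0\to\Fr^*L\to F\to\cE\to0$ is an extension of bundles with flat connection. It does not split, since $\mu_{\min}(F)>t>\mu(M)$. By Theorem \ref{OV} it comes from a non-split Higgs extension of $E|_S$ by $(L,0)$. Such extensions are classified by the first hypercohomology of the complex $E^*\otimes L\otimes\Omega_S^\bullet$. One of the finitely many line bundles $L\equiv-H$ occurs for infinitely many $p$. After enlarging $R$ at the outset, these hypercohomology groups are free over $R$ and commute with base change. So the group is non-zero in characteristic zero.
\end{proof}

\section{Fake quadrics of dimension at least three}
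Let $X$ be a complex projective manifold of dimension $n\geq3$. Until Section \ref{top} we assume:
\begin{enumerate}
\item[(Q1)] $b_2(X)=1$ and $K_X\equiv nH$, where $H$ is an ample generator of $H^2(X,\ZZ)$ modulo torsion;
\item[(Q2)] $p_1(X)H^{n-2}=(n-2)H^n$;
\item[(Q3)] no effective divisor on $X$ is numerically equivalent to $2H$.
\end{enumerate}
From $b_2=1$ we get $h^{2,0}=0$. Also $h^{1,0}=0$, since a non-zero $1$-form $\eta$ would give a non-zero class $i\eta\wedge\bar\eta$ of square zero. So $\Pic(X)=H^2(X,\ZZ)$. By the theorem of Aubin and Yau, $X$ has a K\"ahler--Einstein metric, and $T_X$ is an orthogonal sum of parallel stable subbundles. Each summand gives a parallel $(1,1)$-form, so $T_X$ is stable.

We use two Higgs bundles. The first is $V=\Omega_X(-1)$ with zero Higgs field. The second is
$$E=\OO(1)\oplus T_X(1),\qquad\theta_v(f,w)=(0,fv)\quad\text{for }v\in T_X.$$
Put $\delta=c_3(V)H^{n-3}/H^n$. Since $p_1=2\ch_2(T_X)$, the numbers $\ch_iH^{n-i}/H^n$ for $i=0,1,2,3$ are
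\begin{equation}\label{chern}
\Big(n,\,0,\,-1,\,\frac\delta2\Big)\ \text{ for }V,\qquad\Big(n+1,\,1,\,-\frac12,\,\frac16-\frac\delta2\Big)\ \text{ for }E.
\end{equation}

\subsection{Curves on a very general surface section}
Embed $X$ in a projective space $\PP$ by a multiple $lH$. Choose integers $0\ll m_1\ll\dots\ll m_{n-2}$ and put
$$U=\bigoplus H^0(\PP,\OO_\PP(m_i)),\qquad\cV=\bigoplus\OO_X(m_ilH),\qquad\cM=\ker(U\otimes\OO_X\to\cV).$$
The bundle $\cM(lH)$ is globally generated, because the syzygies among the monomials of a given degree are generated by linear ones. Let $S=S_g\subset X$ be the zero locus of a very general $g\in U$, and let $Y$ be the zero locus of its first $n-3$ components.

By the Noether--Lefschetz theorem \cite{Mo} and the Lefschetz hyperplane theorem, $q(S)=0$ and $\Pic(S)=\Pic(X)$. By the Mehta--Ramanathan theorem \cite[7.2.8]{HL}, $T_X|_S$ is stable. The Koszul complex and Kodaira vanishing give
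\begin{equation}\label{restr}
H^0(X,\cL)\cong H^0(S,\cL)\qquad\text{for }\cL\equiv dH,\ d\leq2l.
\end{equation}
In particular, by (Q3), every curve $D\equiv dH$ on $S$ has $d\geq3$.

\begin{lemma}\label{stable}
Conditions (H2) and (H3) hold for $E$ with $\beta_0=0$, and for $V$ with $\beta_0=-1/n$.
\end{lemma}
\begin{proof}
(H2) follows from (\ref{chern}); for $V$ we have $\eps_2=-1+\frac1{2n}$. A non-zero subsheaf of $V|_S$ of smaller rank has $c\leq-1$, hence $c_{-1/n}<0$.

Let $E'\subset E|_S$ be a saturated Higgs subsheaf of smaller rank. If $E'\subset T_X(1)|_S$, then $c(E')\leq0$. Otherwise $E'$ contains $T_S(1)$, and the image of $T_X(1)|_S$ in $E|_S/E'$ has full rank. This image is a quotient of the ample bundle $\cV(1)|_S$. So $c(E|_S/E')\geq1$, and $c(E')\leq0$.
\end{proof}

\begin{lemma}\label{rigid}
Let $D\equiv dH$ be an integral curve on $S$ such that $\pi^*T_S\to N_D$ extends to $\pi^*T_X$. Then $\deg N_D\geq-\frac3{2d-1}D^2$.
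\end{lemma}
\begin{proof}
Write $\deg N_D=-a\,HD$. The hypothesis gives a surjection of Higgs bundles $\pi^*E\to(N_D(1),0)$ on $\tilde D$. We reduce it modulo $p$ and put $\cE=C^{-1}(E|_S)$ and $P=\Fr^*(N_D(1))$. Theorem \ref{OV} yields a horizontal surjection $\rho:\pi^*\cE\to P$.

Let $\cE_j\subset\cE$ consist of the sections $s$ with $\rho(\nabla_{v_1}\cdots\nabla_{v_i}s)=0$ for all $i<j$ and all local vector fields $v_1,\dots,v_i$. For $s\in\cE_j$ the expression $\rho(\nabla_{v_1}\cdots\nabla_{v_j}s)$ is $\OO$-linear in all arguments and symmetric in the $v_i$. It vanishes if $v_1$ is tangent to $D$, because $\rho$ is horizontal. It therefore defines an injection
$$\cE_j/\cE_{j+1}\hookrightarrow\pi_*(P\otimes N_D^{-j}).$$
For $j<p$ the image is non-zero, as one sees on sections divisible by the $j$-th power of an equation of $D$. Take $k=\lfloor p/d\rfloor$. Then $0\leq c(\cE_k)<d$ and
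$$e(\cE_k)\geq-\frac{p^2}2-\sum_{j<k}d\big(p(1-a)+ja\big)-O(p)=\Big(a-\frac a{2d}-\frac32\Big)p^2-O(p).$$
We have $\nabla\cE_k\subset\cE_{k-1}\otimes\Omega_S\subset\cE_k\otimes\Omega_S(D)$. By Lemma \ref{stable}, invariant subsheaves of smaller rank have $c\leq0$. So all slopes $\mu$ of $\cE_k$ are $O(1)$ by Lemma \ref{slopes}, and (\ref{bog}) gives $e(\cE_k)\leq O(1)$. Letting $p\to\infty$ we get $a\leq3d/(2d-1)$.
\end{proof}

\begin{lemma}\label{curves}
The surface $S$ satisfies (H1).
\end{lemma}
\begin{proof}
Let $\mathcal S=\{(x,g'):g'(x)=0\}\subset X\times U$. Along $S$ there is an exact sequence
$$0\to\cM\to T_{\mathcal S}\to T_X\to0.$$
Normalizations of integral curves in the surfaces $S_{g'}$ are parametrized by countably many smooth varieties over $U$, and we may take $g$ to be a regular value for all of them. Let $D\equiv dH$ be an integral curve on $S$. Then $\pi$ extends to a smooth family $\tilde{\mathcal D}\to\mathcal S$ of normalizations over an analytic neighbourhood of $g$. The normal sheaf of this family restricts to that of $\pi$. So $\pi^*T_S\to N_D$ extends to a map $\rho:\pi^*T_{\mathcal S}\to N_D$ which kills $T_{\tilde{\mathcal D}}$.

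If $\rho$ vanishes on $\cM$, then Lemma \ref{rigid} and $d\geq3$ give $\deg N_D\geq-\frac35D^2$. Assume that it does not. As $\cM(lH)$ is globally generated, $\deg N_D\geq-lHD$, which suffices if $d\geq2l$.

Let $d<2l$. By (\ref{restr}), the curves of the family are cut out by sections $f_{g'}\in H^0(X,\cL)$ of a fixed line bundle, depending holomorphically on $g'$. The dimension of $H^0(X,\cL)$ has a bound $h$ independent of the $m_i$, and we may assume $m_1\geq h$. Write $N_D=\pi^*\cL(-Z)$. The map $\rho$ is the differential of $f_{g'}(x)$. On $\cM$ it is induced by the linear map $\phi:U\to H^0(X,\cL)$ which is the derivative of $g'\mapsto f_{g'}$. In particular there is a $w\in U$ such that $\phi(w)$ does not vanish on $D$.

Let $\mathcal Q$ be the cokernel of $\ker\phi\otimes\OO_S\to\cV|_S$. It has length at most $h$. Otherwise it would have a quotient $\mathcal Q'$ of length $h+1$. The map $U\to H^0(\mathcal Q')$ would be surjective because $m_1\geq h$, although it factors through $U/\ker\phi$.

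If a local function $\varphi$ kills $\mathcal Q$, then $\varphi w$ is the sum of a section of $\cM$ and a section of $\ker\phi\otimes\OO_S$. Hence $\varphi\,\phi(w)$ is a section of $N_D$. It follows that
$$\deg Z\leq D^2+\sum_x\operatorname{length}(\mathcal Q_x)\operatorname{mult}_xD.$$
At a point of multiplicity $k$ the partial derivatives vanish to order at least $k-1$, so $k(k-1)\leq\deg Z$. Therefore $\deg Z\leq D^2+h(1+\sqrt{\deg Z})$. Since $D^2\geq m_1$ is large compared with $h$, we get $\deg Z\leq\frac53D^2$. Thus $\deg N_D=D^2-\deg Z\geq-\frac23D^2$.
\end{proof}

\subsection{Uniformization}
\begin{thm}\label{unif}
Let $X$ be a projective manifold of dimension $n\geq3$ which satisfies (Q1)--(Q3). Then
$$0\leq\delta\leq\frac43+\frac2{3n}.$$
Moreover $\delta=0$ if and only if the universal covering of $X$ is the Lie ball.
\end{thm}
\begin{proof}
By Lemmas \ref{stable} and \ref{curves}, Theorem \ref{ineq} applies to $E|_Y$ and to $V|_Y$. By (\ref{chern}) it gives
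$$\frac16-\frac\delta2\leq\frac16,\qquad\frac\delta2-\frac1n+\frac1{6n^2}\leq\frac23\Big(1-\frac1{2n}\Big)^2.$$
These are the two bounds. If $X$ is covered by the Lie ball, then $\delta=0$ by Hirzebruch proportionality, because $\Omega_{Q_n}(1)$ is self-dual.

Suppose that $\delta=0$. By Theorem \ref{equal} there is a line bundle $L\equiv-H$ such that $E^*\otimes L\otimes\Omega_S^\bullet$ has non-zero first hypercohomology. Let $\Lambda\equiv-2H$ be the line bundle on $X$ which restricts to $L(-1)$. The complex is the tensor product of $\Lambda$ with the direct sum of
$$\OO_S,\qquad[\Omega_X|_S\to\Omega_S],\qquad[\Omega_X\otimes\Omega_S\to\Omega_S^2],\qquad\Omega_X\otimes\Omega_S^2,$$
which begin in degrees $0,0,1,2$. The first two summands contribute $H^1(S,\Lambda)$ and $H^1(S,\cV^*\otimes\Lambda)$, and these are zero by Kodaira vanishing. Hence
$$H^0(S,\Omega_X\otimes\Omega_S\otimes\Lambda)\neq0.$$

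There are only finitely many $\Lambda\equiv-2H$. So we may assume $m_1$ chosen such that the twists of $\Omega_X\otimes\Lambda$ and $\Omega_X^{\otimes2}\otimes\Lambda$ by $-kH$, $k\geq m_1$, have no cohomology in degrees $<n$. The Koszul complex then shows that $H^1(S,\Omega_X\otimes\cV^*\otimes\Lambda)=0$, and that sections of $\Omega_X^{\otimes2}\otimes\Lambda$ extend from $S$ to $X$. We obtain a non-zero section
$$q\in H^0(X,\Omega_X\otimes\Omega_X\otimes\Lambda).$$
It is symmetric, since $H^0(X,\Omega_X^2\otimes\Lambda)=0$ by Akizuki--Nakano vanishing. The map $q:T_X\to\Omega_X\otimes\Lambda$ is a non-zero map between stable bundles of the same slope, hence an isomorphism. Thus $q$ is a holomorphic conformal structure. By a theorem of Kobayashi and Ochiai \cite{KO2}, a compact K\"ahler--Einstein manifold of negative Ricci curvature with a holomorphic conformal structure is covered by the Lie ball.
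\end{proof}

\begin{remark}
Condition (Q3) is used only to ensure $d\geq3$ in Lemma \ref{curves}. We do not know whether it can be omitted from Theorem \ref{unif}. It holds automatically in the application below.
\end{remark}

\subsection{Manifolds homeomorphic to a quadric}\label{top}
Recall that $H^*(Q_n,\ZZ)$ is torsion-free and vanishes in odd degrees. The group $H^{2i}$, $0\leq i\leq n$, has rank one unless $2i=n$, when it has rank two. For $2i<n$ it is generated by the $i$-th power of the hyperplane class. The following lemma is essentially Brieskorn's theorem \cite{Br}; we include the short proof.

\begin{lemma}\label{brieskorn}
Let $X$ be a compact K\"ahler manifold which is homeomorphic, but not biholomorphic, to $Q_n$, $n\geq3$. Then $n$ is even, and $X$ is projective and satisfies (Q1)--(Q3). It has the Hodge numbers of $Q_n$, and
\begin{equation}\label{pont}
H^n=2,\qquad c(T_X)\,c(\Omega_X)=(1-H^2)^{n+2}(1-4H^2)^{-1},
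\end{equation}
where $c$ now denotes the total Chern class.
\end{lemma}
\begin{proof}
Since $h^{i,i}\geq1$ and $h^{i,j}=h^{j,i}$, the Betti numbers force $h^{i,j}=0$ for $i\neq j$. So $X$ is projective, $\chi(\OO_X)=1$, and $\Pic(X)=\ZZ H$ with $H$ ample. The class $H$ corresponds up to sign to the hyperplane class. Now (\ref{pont}) follows from Novikov's theorem on the topological invariance of rational Pontryagin classes.

By the invariance of $w_2$ we can write $c_1(X)=(n+2k)H$ with $k\in\ZZ$. The Todd class is $e^{c_1/2}\hat A$, and $\hat A$ depends only on the Pontryagin classes. Hence
$$1=\chi(\OO_X)=\chi(Q_n,\OO(k))=\frac{(2k+n)(k+1)\cdots(k+n-1)}{n!}.$$
So $k=0$, or $n$ is even and $k=-n$. If $k=0$, then $X\cong Q_n$ by the characterization of quadrics of Kobayashi and Ochiai \cite{KO1}. Thus $n$ is even and $K_X=nH$. Finally $2H$ is not effective, because $h^0(nH)=h^{n,0}=0$.
\end{proof}

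\begin{thm}\label{main}
A compact K\"ahler manifold homeomorphic to $Q_n$, $n\geq3$, is biholomorphic to $Q_n$.
\end{thm}
\begin{proof}
Let $X$ be a counterexample. By Lemma \ref{brieskorn} and Theorem \ref{unif}, $n$ is even and $0\leq\delta<2$. As $X$ is compact and simply connected, it is not covered by the Lie ball. So it suffices to prove that $\delta=0$.

Put $c_i=c_i(\Omega_X)$ and $\omega=c_3(V)$, and define $\gamma_i$ by $\sum\gamma_i=(1+H)^{n+2}(1+2H)^{-1}$. The classes $\gamma_i$ satisfy the same relations (\ref{pont}) as the $c_i$. We have
$$c_1=\gamma_1,\qquad c_2=\gamma_2,\qquad c_3=\gamma_3+\omega,\qquad c_n=\gamma_n,$$
the last equality by the invariance of the Euler number. Also $c_1(V)=0$ and $c_2(V)=H^2$.

Let $n\geq8$. Then $H^6(X,\ZZ)=\ZZ H^3$ and $\omega=\delta H^3$. By Wu's formula,
$$\omega\equiv Sq^2c_2(V)+c_1(V)c_2(V)=Sq^2(H^2)=0\pmod2.$$
So $\delta$ is an even integer, and $\delta=0$.

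Let $n=4$. The class $2c_4-2c_1c_3+c_2^2$ is determined by (\ref{pont}). Hence $c_1\omega=0$, and $\delta=0$.

Let $n=6$. Here $\gamma_1=6H$, $\gamma_2=16H^2$ and $\gamma_3=24H^3$. The relation used for $n=4$ now gives $c_4=\gamma_4+6H\omega$. By a theorem of Libgober and Wood \cite{LW}, the Chern number $c_1c_{n-1}$ is determined by the Hodge numbers, so $c_1c_5=\gamma_1\gamma_5$. The class $2c_6-2c_1c_5+2c_2c_4-c_3^2$ is determined by (\ref{pont}), and this gives
$$\omega^2=144\,H^3\omega=288\,\delta.$$
The intersection form of $Q_6$ has signature $(1,1)$. Therefore $2\omega^2\leq(H^3\omega)^2=4\delta^2$, that is, $144\,\delta\leq\delta^2$. Since $0\leq\delta<2$, we get $\delta=0$.
\end{proof}

\end{document}
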